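\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bm}{\overline{m}}
\newcommand{\vt}{\vartheta}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\TV}{\operatorname{TV}}

\title{Asymptotically Efficient Social Learning With Rational Agents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast rational agents learn on a network when they repeatedly receive private signals and see their neighbors' estimates. The unknown is the vector parameter of a regular statistical model. Each agent minimizes its own discounted squared error, and no update rule is prescribed. Under a convex form of global observability and strong connectivity in the mean, every agent in every equilibrium attains the inverse of the centralized Fisher information. Its mean squared error exceeds that of the centralized Bayes estimator by $O(t^{-3/2})$, and efficiency survives rounding of the estimates. For myopic agents on undirected networks the excess is, on average, of the optimal order $t^{-2}$, which corresponds to a bounded lag behind a fusion center. For finitely many hypotheses, Bayesian agents who report their beliefs learn at exactly the centralized almost sure exponential rate. The proofs carry the mixed time-scale analysis of \emph{consensus} + \emph{innovations} estimators over to a setting with no recursion and no gains, in which rationality itself separates the two time scales.
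\end{abstract}

\begin{IEEEkeywords}
Social learning, Bayesian agents, speed of learning, asymptotic efficiency, consensus + innovations.
\end{IEEEkeywords}

\section{Introduction}
\label{sec:intro}

\subsection{Motivation}
A group of $N$ agents wants to learn a common unknown state. In every period each agent receives a private signal, sees the past actions of its neighbors in a network, and acts in its own interest. If a designer may prescribe the messages and the update rules, every agent can be made asymptotically as accurate as a fusion center that sees all signals~\cite{KM}. We ask whether rational agents reach this accuracy without a designer. Gale and Kariv~\cite{GK} named the speed of rational learning in networks as an open problem. The difficulty is that an agent must separate what is new in a neighbor's action from what it has already heard along other paths. On general networks this inference is computationally intractable~\cite{HJMR}.

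With finitely many actions, rational learning is known to be inefficient: its speed stays bounded as the network grows~\cite{HMST,HST,Brandl}. When the actions are estimates or beliefs, the speed on general networks has, to our knowledge, remained open. Rich actions do not by themselves guarantee efficiency, because an estimate merges many sources and an observer may be unable to separate them. For short-lived agents this confounding can destroy almost all of the information~\cite{DH}. We settle the question for long-lived agents, as follows.

\noindent\textbf{Efficiency in every equilibrium}: Consider a regular parametric model and a network that may be directed and random. Whether the agents are myopic or forward-looking, each of them is asymptotically efficient with respect to the Fisher information of the whole group (Theorem~\ref{th:eff}). No agent needs to be able to identify the parameter alone. The total excess loss over the fusion center, summed over all time, is finite.

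\noindent\textbf{Bounded lag}: Myopic agents on an undirected network trail the fusion center by a bounded number of periods on average. No strategy can improve this order (Theorem~\ref{th:lag}).

\noindent\textbf{Centralized exponential rate}: With finitely many states, the posterior log-odds of agents who report their beliefs grow at the sum of all agents' Kullback--Leibler divergences. This holds even if the reported log-odds have errors of size $o(t)$ (Theorem~\ref{th:finite}).

The method comes from Kar and Moura~\cite{KM}. Their estimator is driven by a consensus potential and an innovation potential, with gains chosen so that the first dominates. The agents then agree to within $o(t^{-1/2})$, and on the scale of the estimation error the network acts as one estimator. An auxiliary consistent estimate locates the parameter, monotonicity of the summed innovations supplies a Lyapunov function, and a linearization identifies the limit.

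Rational agents run no such recursion, but both potentials have counterparts. The innovation potential comes from optimality: an agent's error is orthogonal to its own score. The consensus potential comes from imitation: an agent can always copy a neighbor, so squared disagreement is bounded by gains in accuracy. The accuracy gained between times $T$ and $2T$ is $O(1/T)$, and it is spread over $T$ periods. Disagreement is therefore typically of order $1/t$, while the error is of order $t^{-1/2}$. Two further steps complete the argument. The first is an inequality that converts disagreement into distance from the centralized estimate (Theorem~\ref{th:generic}). The second is a martingale cancellation along undirected links, which gives the sharp second-order term.

\noindent\textbf{A closer look at earlier work}: The literature that follows Aumann~\cite{Aumann} shows that rational agents come to agree~\cite{GP,BV,TA,GK,RSV}. With a single signal per agent, agreement yields the pooled estimate in Gaussian models~\cite{TA,MOT}, and the pooled belief for a binary state with conditionally independent signals~\cite{MST}. These are statements about a fixed stock of information. With repeated signals there is always news that has not yet spread, and the issue is how large this backlog becomes. Li and Tan~\cite{LT} show that reports can be decoded on tree-like unions of cliques. Generic exact reports can also be decoded when information is finite~\cite{GP}. Our results need neither a special topology nor genericity.

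For repeated signals, the bound for finite action sets is due to Harel, Mossel, Strack and Tamuz~\cite{HMST} on complete networks, and to Huang, Strack and Tamuz~\cite{HST} for all strongly connected networks and all equilibria. Brandl~\cite{Brandl} extends it to the slowest agent under arbitrary strategies. Recent work shows that agents with coarse actions can still outperform an isolated learner~\cite{Liu,Rosp}. With continuous actions, aggregation can be impaired by noisy observation~\cite{Vives} or by short lives~\cite{DH,DGH}. For reported beliefs, exact rates are known for non-Bayesian rules~\cite{MTJ,LJS}, whereas for Bayesian agents the centralized rate is known as an upper bound~\cite{RJ}. Theorem~\ref{th:finite} shows that this bound is attained.

Several of our ingredients are borrowed. The imitation principle is standard~\cite{GK,RSV,HST}, and bounding squared disagreement by gains in accuracy goes back to Aaronson~\cite{Aaronson}. Summing agent-wise orthogonality relations to obtain accuracy underlies the separability condition of~\cite{DS,Ostrovsky} and the analysis of linear predictors in~\cite{KRR}; see also~\cite{FNW}.

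The paper is arranged as follows. Section~\ref{sec:model} describes the signals. Section~\ref{sec:rational} describes the agents' behavior and states the main results. Section~\ref{sec:generic} proves the inequality relating agreement to accuracy, and Section~\ref{sec:proofs} derives the main results. Section~\ref{sec:disc} discusses the assumptions and the limits of the results, and Section~\ref{sec:concl} concludes.

\subsection{Notation}
We write $|\cdot|$ for the Euclidean norm and for the induced norms of matrices and multilinear maps. For a random vector $U$, $\|U\|=(\E|U|^2)^{1/2}$. The convex hull of a set $S$ is $\conv S$, and $\mathbf{1}_A$ is the indicator of $A$. Time is indexed by $t=1,2,\ldots$. The unknown state is a random variable $\theta$, and $\vt,\vt'$ denote possible values of it. The symbols $\Pb$ and $\E$ include averaging over $\theta$, while $\Pb_\vt$ and $\E_\vt$ condition on $\theta=\vt$. Constants $C,c>0$ may change from line to line. They may depend on the model, the network and the discount factors, but not on time or on the equilibrium.

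\section{Multi-Agent Sensing Model}
\label{sec:model}

\subsection{Sensing Model}
There are $N\ge2$ agents. At time $t$, agent $n$ receives a signal $y_n(t)$ with density $f_n(\cdot\,|\,\theta)$ with respect to a $\sigma$-finite measure. Given $\theta$, the signals are independent across agents and times. Put $\ell_n(y,x)=\log f_n(y\,|\,x)$. All derivatives are taken in $x$.

\begin{assumption}
\label{ass:reg}
There is a compact convex set $\X\subset\R^M$ with the following properties.
\begin{itemize}
\item[(1)] The prior density $\pi$ of $\theta$ is continuously differentiable on $\R^M$, has support $\Theta\subseteq\X$, and satisfies $\E|\nabla\log\pi(\theta)|^2<\infty$.
\item[(2)] Each $\ell_n(y,\cdot)$ is three times continuously differentiable on a neighborhood of $\X$. Its first three derivatives are bounded on $\X$ by $m_n(y)$, where $\sup_{\vt\in\Theta}\E_\vt[m_n(y_n(1))^4]<\infty$.
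\item[(3)] For $\vt\in\Theta$, the score $\nabla\ell_n(y_n(1),\vt)$ has mean zero under $\Pb_\vt$ and covariance $I_n(\vt)=-\E_\vt[\nabla^2\ell_n(y_n(1),\vt)]$. The eigenvalues of the centralized Fisher information $I(\vt)=\sum_nI_n(\vt)$ are at least $\mu>0$ on $\Theta$.
\end{itemize}
\end{assumption}

Let $\TV_n(\vt,\vt')$ be the total variation distance between $f_n(\cdot\,|\,\vt)$ and $f_n(\cdot\,|\,\vt')$. It is continuous on $\Theta\times\Theta$ by Scheff\'e's lemma. For $\eta\ge0$ define the compact convex set
\[
\K_n^\eta(\vt)=\conv\{\vt'\in\Theta:\TV_n(\vt,\vt')\le\eta\}.
\]
Thus $\K_n^0(\vt)$ is the convex hull of the states that agent $n$ cannot distinguish from $\vt$.

\begin{assumption}
\label{ass:obs}
The model is convexly observable: $\bigcap_n\K_n^0(\vt)=\{\vt\}$ for every $\vt\in\Theta$.
\end{assumption}

\begin{remark}
Assumption~\ref{ass:obs} holds if each coordinate of $\theta$ is identified by some agent. It also holds if the $\ell_n(y,\cdot)$ are concave and the joint signal law identifies $x\in\X$. In that case the points that agent $n$ confuses with $\vt$ are the maximizers of a concave expected log-likelihood, so they form a convex set. This covers the globally observable exponential families of~\cite{KM}, with any prior as in Assumption~\ref{ass:reg}. Section~\ref{sec:disc} shows that the convex hulls cannot be omitted.
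\end{remark}

\subsection{Some Preliminaries}
Define the average scores and the average envelope
\[
g_n^t(x)=\frac1t\sum_{s=1}^t\nabla\ell_n(y_n(s),x),\qquad g^t(x)=\sum_{n=1}^Ng_n^t(x),\qquad \bm_t=\frac1t\sum_{n=1}^N\sum_{s=1}^tm_n(y_n(s)).
\]
On $\X$, the functions $g_n^t$, $g^t$ and their first two derivatives are bounded by $\bm_t$. Put
\[
L=1+\sum_n\sup_{\vt\in\Theta}\E_\vt[m_n(y_n(1))],\qquad r_0=\frac{\mu}{4L},\qquad
\mathcal E_t=\{\bm_t\le L,\ |\nabla g^t(\theta)+I(\theta)|\le\mu/4\}.
\]

\begin{proposition}
\label{prop:prel}
Let Assumption~\ref{ass:reg} hold.
\begin{itemize}
\item[(1)] The quantities $\E|g_n^t(\theta)|^4$, $\E|\nabla g^t(\theta)+I(\theta)|^4$ and $\Pb(\mathcal E_t^c)$ are at most $Ct^{-2}$.
\item[(2)] If $0\le U\le C$, then $\E[\bm_t^{\,j}U]\le C(\E U+t^{-2})$ for $j=1,2$.
\item[(3)] On $\mathcal E_t$, all $x,x'\in\X$ within distance $r_0$ of $\theta$ satisfy
\begin{equation}
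\label{eq:mono}
(x'-x)^\top\big(g^t(x)-g^t(x')\big)\ge\tfrac\mu2|x-x'|^2 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
An average of $t$ centered i.i.d.\ variables with bounded fourth moment has fourth moment $O(t^{-2})$. Apply this conditionally on $\theta$ to $g_n^t(\theta)$, to $\nabla g^t(\theta)+I(\theta)$ and to $W=\bm_t-\E[\bm_t\,|\,\theta]$. On $\{\bm_t>L\}$ we have $W>1$ and $\bm_t\le LW$. Markov's inequality now gives (1). Also $\E[\bm_t^{\,j}\mathbf 1_{\{\bm_t>L\}}]\le L^2\,\E W^4$, which gives (2). On $\mathcal E_t$, every $x\in\X$ with $|x-\theta|\le r_0$ satisfies $|\nabla g^t(x)+I(\theta)|\le\mu/4+Lr_0=\mu/2$. Integrating along the segment from $x$ to $x'$ gives (3).
\end{proof}

The model also contains random links and private random seeds, introduced below, which are independent of the state and the signals. Let $\F^*(t)$ be generated by all signals up to time $t$ together with all links and seeds. The centralized Bayes estimate, its risk, and the efficiency constant are
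\[
x^*(t)=\E[\theta\,|\,\F^*(t)],\qquad v^*(t)=\|x^*(t)-\theta\|^2,\qquad \gamma=\E\tr I(\theta)^{-1}.
\]
Lemma~\ref{lm:cent} below shows that $v^*(t)=\gamma/t+O(t^{-3/2})$.

\begin{definition}
\label{def:eff}
A sequence of $\F^*(t)$-measurable estimates $a(t)$ is asymptotically efficient if
\[
\sqrt t\,\big\|a(t)-\theta-I(\theta)^{-1}g^t(\theta)\big\|\to0 .
\]
\end{definition}

For such a sequence, $t\,\E|a(t)-\theta|^2\to\gamma$. By the central limit theorem, $(\theta,\sqrt t(a(t)-\theta))$ also converges in law to $(\theta,I(\theta)^{-1/2}Z)$, where $Z$ is standard normal and independent of $\theta$.

\section{Rational Learning on a Network}
\label{sec:rational}

\subsection{Interaction Model and Assumptions}
At time $t$, after receiving $y_n(t)$, agent $n$ takes an action $a_n(t)\in\X$. It sees the time-$t$ action of agent $l$, before its own next move, if the link indicator $\zeta_{ln}(t)\in\{0,1\}$ equals one.

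\begin{assumption}
\label{ass:conn}
The arrays $(\zeta_{ln}(t))_{l\ne n}$ are i.i.d.\ in $t$ and independent of the state, the signals and the seeds. The directed graph with an edge $l\to n$ whenever $p_{ln}=\Pb(\zeta_{ln}(t)=1)>0$ is strongly connected.
\end{assumption}

Fixed networks are a special case. We call the network \emph{undirected} if $\zeta_{ln}(t)=\zeta_{nl}(t)$ for all $l,n,t$. Actions may be rounded before they are seen.

\begin{assumption}
\label{ass:round}
Observers of agent $l$ see the report $b_l(t)=q_t(a_l(t))$. The measurable maps $q_t$ satisfy $|q_t(a)-a|\le Ct^{-\kappa}$ for some $\kappa\in(1/2,1]$.
\end{assumption}

Exact observation, $q_t(a)=a$, corresponds to $\kappa=1$. The information $\F_n(t)$ of agent $n$ is generated by its seed, its signals up to time $t$, and the pairs $(\zeta_{ln}(s),\zeta_{ln}(s)b_l(s))$ for $s<t$ and $l\neq n$. A strategy chooses $a_n(t)$ as a measurable function of these variables. Given a strategy profile, define
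\[
x_n(t)=\E[\theta\,|\,\F_n(t)],\qquad v_n(t)=\|x_n(t)-\theta\|^2,\qquad e_n(t)=v_n(t)-v^*(t)=\|x_n(t)-x^*(t)\|^2 .
\]
The last identity holds because $\F_n(t)\subseteq\F^*(t)$.

\begin{definition}
\label{def:eq}
A strategy profile is an equilibrium if every agent $n$ is of one of two kinds. A \emph{myopic} agent plays $a_n(t)=x_n(t)$ for all $t$. A \emph{forward-looking} agent has a discount factor $\rho_n\in(0,1)$ and minimizes $\sum_t\rho_n^t\,\E|a_n(t)-\theta|^2$, given the strategies of the others.
\end{definition}

If all agents are myopic, the equilibrium exists and is almost surely unique, by induction on $t$. A forward-looking agent may distort its action in order to elicit more informative reports later.

\subsection{Main Results}
We now state the results. They are proved in Section~\ref{sec:proofs}.

\begin{theorem}
\label{th:eff}
Let Assumptions~\ref{ass:reg}, \ref{ass:obs}, \ref{ass:conn} and~\ref{ass:round} hold. In every equilibrium, for every $n$ and $t$,
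\begin{equation}
\label{eq:main}
\E|a_n(t)-\theta|^2-v^*(t)=\|a_n(t)-x^*(t)\|^2\le C\,t^{-1/2-\kappa}.
\end{equation}
In particular, the actions of every agent are asymptotically efficient.
\end{theorem}

With exact observation the bound is $Ct^{-3/2}$. In all cases it is summable, whereas $\sum_{t\le T}v^*(t)\sim\gamma\log T$.

Since $\gamma/(t-k)-\gamma/t\sim\gamma k/t^2$, the quantity $t^2e_n(t)/\gamma$ measures the number of periods by which agent $n$ trails the fusion center. The next result determines its order.

\begin{theorem}
\label{th:lag}
Let the assumptions of Theorem~\ref{th:eff} hold.
\begin{itemize}
\item[(1)] Suppose that the network is undirected, observation is exact and all agents are myopic. Then for every $n$,
\[
\sup_{T\ge1}\ \frac1T\sum_{t=T}^{2T-1}t^2e_n(t)<\infty .
\]
\item[(2)] Suppose that $\E\tr I_l(\theta)>0$ for some $l\ne n$. Then $\liminf_{t\to\infty}t^2e_n(t)>0$ under every strategy profile.
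\end{itemize}
\end{theorem}

The last result concerns finitely many states and does not use Assumptions~\ref{ass:reg} and~\ref{ass:obs}. The reports are now beliefs, and $\F_n(t)$ is generated by agent $n$'s signals and its neighbors' past reports.

\begin{theorem}
\label{th:finite}
Let $\Theta$ be finite, with a positive prior. For each $l$, let the signal laws under different states be mutually absolutely continuous, with finite Kullback--Leibler divergences $D_l(\vt,\vt')$. Let the network be a fixed strongly connected directed graph. Suppose that at each time $t$ every agent reports its posterior log-odds for all pairs of states. The reports are functions of its information and have additive error at most $h_t$, where $h_t=o(t)$ is deterministic. Then, for all $n$ and $\vt\ne\vt'$,
\[
\lim_{t\to\infty}\frac1t\log\frac{\Pb(\theta=\vt\,|\,\F_n(t))}{\Pb(\theta=\vt'\,|\,\F_n(t))}=\sum_{l=1}^ND_l(\vt,\vt')\qquad\Pb_\vt\text{-a.s.}
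\]
\end{theorem}

The limit is the rate of an observer who sees all signals.

\section{A Generic Agreement Bound}
\label{sec:generic}

This section makes no reference to a network or to behavior. Assumptions~\ref{ass:reg} and~\ref{ass:obs} are in force. Fix $t$ and any $\sigma$-algebras satisfying
\begin{equation}
\label{eq:pattern}
\sigma(y_n(1),\ldots,y_n(t))\subseteq\F_n\subseteq\F^*(t),\qquad n=1,\ldots,N .
\end{equation}
Write $x_n=\E[\theta\,|\,\F_n]$, $x^*=x^*(t)$ and $\delta=\max_{n,l}\|x_n-x_l\|$. These estimates lie in $\X$, so they are bounded. The constants below do not depend on $t$ or on the choice of the $\F_n$.

\begin{theorem}
\label{th:generic}
For every $n$,
\begin{equation}
\label{eq:generic}
\|x_n-x^*\|^2\le C(\delta^2+t^{-2})+\frac4\mu\sum_{l=1}^N\E\big[(x_l-x_n)^\top g_l^t(\theta)\big].
\end{equation}
Consequently,
\begin{equation}
\label{eq:generic2}
\|x_n-x^*\|^2\le C\big(\delta^2+\delta\,t^{-1/2}+t^{-2}\big).
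\end{equation}
\end{theorem}

Thus agreement to within $o(t^{-1/2})$ forces efficiency, however the agreement was reached. The proof rests on two lemmas. The first uses auxiliary estimates, which need not be efficient, to confine the agents to the region where~\eqref{eq:mono} applies.

\begin{lemma}
\label{lm:aux}
For every $r>0$ there is a constant $C$ such that
\[
\Pb(|x_n-\theta|>r)\le C(t^{-2}+\delta^2)\quad\text{for all }n,\qquad \Pb(|x^*-\theta|>r)\le Ct^{-2}.
\]
\end{lemma}

\begin{proof}
There is $\eta>0$ such that, for $\vt\in\Theta$ and $x\in\X$,
\begin{equation}
\label{eq:compact}
\operatorname{dist}\big(x,\K_l^{2\eta}(\vt)\big)\le2\eta\ \text{ for all }l\quad\Longrightarrow\quad|x-\vt|\le r .
\end{equation}
Otherwise there are counterexamples with $\eta\to0$. By Carath\'eodory's theorem, each point of $\K_l^{2\eta}(\vt)$ is a convex combination of $M+1$ points of the generating set. Pass to a subsequence along which $x$, $\vt$, these points and their weights converge. By continuity of $\TV_l$, the limits satisfy $x\in\bigcap_l\K_l^0(\vt)$ and $|x-\vt|\ge r$. This contradicts Assumption~\ref{ass:obs}.

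For each $l$ we use the minimum distance estimate of Yatracos~\cite{Yatracos}. Take a finite $\eta/8$-net $\{\vt_i\}$ of $\Theta$ for $\TV_l$, and let $A_{ij}=\{y:f_l(y|\vt_i)>f_l(y|\vt_j)\}$. Let $\breve\theta_l$ be the net point whose law minimizes the largest deviation, over the sets $A_{ij}$, from the empirical law of $y_l(1),\ldots,y_l(t)$. Suppose that the empirical law is within $\eta/4$ of the true law on all these sets. Then both $\breve\theta_l$ and the net point nearest to $\theta$ have deviation at most $3\eta/8$. They are therefore within $3\eta/4$ of each other in $\TV_l$, and $\TV_l(\breve\theta_l,\theta)\le\eta$. By Hoeffding's inequality, the event $F_l=\{\TV_l(\breve\theta_l,\theta)>\eta\}$ has probability at most $Ce^{-ct}$.

Let $\widetilde\theta_l$ equal $\breve\theta_l$ on $F_l$ and $\theta$ elsewhere. It lies in the compact convex set $\K_l^\eta(\breve\theta_l)$, which is determined by $\F_l$. So does its conditional mean given $\F_l$. Hence
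\[
\operatorname{dist}\big(x_l,\K_l^\eta(\breve\theta_l)\big)\le\chi_l:=\operatorname{diam}(\X)\,\Pb(F_l\,|\,\F_l).
\]
Outside $F_l$ we have $\K_l^\eta(\breve\theta_l)\subseteq\K_l^{2\eta}(\theta)$. By~\eqref{eq:compact}, $|x_n-\theta|\le r$ unless, for some $l$, one of the events $F_l$, $\{\chi_l>\eta\}$ or $\{|x_n-x_l|>\eta\}$ occurs. By Markov's inequality their total probability is at most $C(e^{-ct}+\delta^2)$. This proves the first claim. The second is the special case $\F_1=\cdots=\F_N=\F^*(t)$, in which $\delta=0$.
\end{proof}

The second lemma linearizes the centralized estimate. Its proof is in Appendix~\ref{app:cent}.

\begin{lemma}
\label{lm:cent}
For every $l$,
\begin{gather}
\big\|g_l^t(x^*)-\E[g_l^t(\theta)\,|\,\F^*(t)]\big\|\le C/t,\qquad\|g^t(x^*)\|\le C/t,\label{eq:cent1}\\
\big\|x^*-\theta-I(\theta)^{-1}g^t(\theta)\big\|\le C/t .\label{eq:cent2}
\end{gather}
In particular, $|v^*(t)-\gamma/t|\le Ct^{-3/2}$.
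\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:generic}]
Put $u=x^*-x_n$ and $d_l=x_l-x_n$. We bound the innovation potential
\[
H=\E\big[u^\top g^t(x_n)\big]
\]
from below by monotonicity, and from above by orthogonality and agreement.

Let $\mathcal A=\mathcal E_t\cap\{|x_n-\theta|\le r_0\}\cap\{|x^*-\theta|\le r_0\}$. Proposition~\ref{prop:prel} and Lemma~\ref{lm:aux} give $\Pb(\mathcal A^c)\le C(\delta^2+t^{-2})$. Using~\eqref{eq:mono} on $\mathcal A$ and the envelope bound on $\mathcal A^c$,
\[
u^\top\big(g^t(x_n)-g^t(x^*)\big)\ge\tfrac\mu2|u|^2-C(1+\bm_t)\mathbf 1_{\mathcal A^c}.
\]
Take expectations and apply Proposition~\ref{prop:prel}(2) and~\eqref{eq:cent1}. This gives
\begin{equation}
\label{eq:Hlow}
H\ge\tfrac\mu2\|u\|^2-C\|u\|/t-C(\delta^2+t^{-2}).
\end{equation}

The vector $g_l^t(x_l)$ is $\F_l$-measurable, and $\E[x^*\,|\,\F_l]=x_l$. Hence $\E[(x^*-x_l)^\top g_l^t(x_l)]=0$. Since $x^*-x_l=u-d_l$, this says that $\E[u^\top g_l^t(x_l)]=\E[d_l^\top g_l^t(x_l)]$. As $d_l$ is $\F^*(t)$-measurable, we obtain
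\begin{align*}
\E[u^\top g_l^t(x_n)]
={}&\E\big[u^\top(g_l^t(x_n)-g_l^t(x_l))\big]+\E\big[d_l^\top(g_l^t(x_l)-g_l^t(x^*))\big]\\
&+\E\big[d_l^\top\big(g_l^t(x^*)-\E[g_l^t(\theta)\,|\,\F^*(t)]\big)\big]+\E\big[d_l^\top g_l^t(\theta)\big].
\end{align*}
The first two terms sum to at most $\E[\bm_t(2|u||d_l|+|d_l|^2)]$. By Proposition~\ref{prop:prel}(2), this is at most $C(\|u\|\delta+\delta^2+t^{-2})$. The third term is at most $C\delta/t$ by~\eqref{eq:cent1}. Summing over $l$,
\begin{equation}
\label{eq:Hup}
H\le C\|u\|\delta+C(\delta^2+t^{-2})+\sum_l\E\big[d_l^\top g_l^t(\theta)\big].
\end{equation}
Combine~\eqref{eq:Hlow} and~\eqref{eq:Hup}, and use $C\|u\|(\delta+1/t)\le\frac\mu4\|u\|^2+C(\delta^2+t^{-2})$. This proves~\eqref{eq:generic}. Since $\|g_l^t(\theta)\|\le Ct^{-1/2}$, \eqref{eq:generic2} follows from the Cauchy--Schwarz inequality.
\end{proof}

\section{Proofs of Main Results}
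\label{sec:proofs}

\subsection{Rationality Separates the Time Scales}
Fix an equilibrium under the assumptions of Theorem~\ref{th:eff}. The $\sigma$-algebras $\F_n(t)$ satisfy~\eqref{eq:pattern}. Define
\begin{gather*}
\delta(t)=\max_{n,l}\|x_n(t)-x_l(t)\|,\qquad e(t)=\max_ne_n(t),\qquad\epsilon_n(t)=\|a_n(t)-x_n(t)\|^2,\\
w_n(t)=v_n(t)-v_n(t+1)=\|x_n(t+1)-x_n(t)\|^2 .
\end{gather*}
For $1\le s<t$, put $R(s,t)=e(s)+(t-s)s^{-2}+s^{-3/2}$. The risk $v_n$ is nonincreasing and is at least $v^*$. So Lemma~\ref{lm:cent} gives, for every $j\ge0$,
\begin{equation}
\label{eq:budget}
\sum_{k=s}^{t-1}w_n(k+j)\le v_n(s)-v^*(t+j)\le C(1+j)R(s,t).
\end{equation}
The next lemma bounds both strategic distortion and disagreement by this gain in accuracy.

\begin{lemma}
\label{lm:agree}
For all $n$ and $1\le s<t$,
\begin{equation}
\label{eq:agree}
\sum_{k=s}^{t-1}\epsilon_n(k)\le CR(s,t),\qquad\sum_{k=s}^{t-1}\delta(k)^2\le CR(s,t)+C(t-s)s^{-2\kappa}.
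\end{equation}
\end{lemma}

\begin{proof}
A myopic agent has $\epsilon_n=0$. A forward-looking agent can follow its strategy before time $k$ and play $x_n(k)$ at all times from $k$ on. Its loss in each of these periods is then $v_n(k)$, whatever the others do. Its equilibrium loss at time $k+j$ is $v_n(k+j)+\epsilon_n(k+j)$. The deviation is not profitable, so
\[
\epsilon_n(k)\le\sum_{j\ge1}\rho_n^j\big(v_n(k)-v_n(k+j)\big)=\sum_{j\ge0}\frac{\rho_n^{j+1}}{1-\rho_n}\,w_n(k+j).
\]
Summing over $k$ and using~\eqref{eq:budget} proves the first inequality.

Now fix an edge $l\to n$ and a time $k$. Write $\zeta=\zeta_{ln}(k)$, $p=p_{ln}$, $b=b_l(k)$ and $x^+=x_n(k+1)$. The report $b$ is $\F_l(k)$-measurable. Hence
\[
\|b-\theta\|^2=v_l(k)+\beta_l(k),\qquad\beta_l(k):=\|b-x_l(k)\|^2\le2\epsilon_l(k)+Ck^{-2\kappa}.
\]
For $z=b$ and for $z=x_n(k)$, the vector $\zeta(z-x^+)$ is $\F_n(k+1)$-measurable, and $\zeta$ is independent of $(z,\theta)$. Therefore
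\[
p\,\|z-\theta\|^2=\E\big[\zeta|x^+-\theta|^2\big]+\E\big[\zeta|z-x^+|^2\big].
\]
Subtracting the two identities gives
\[
\E\big[\zeta|b-x^+|^2\big]\le p\big(v_l(k)-v_n(k)+\beta_l(k)\big)+w_n(k).
\]
Also $p\|b-x_n(k)\|^2=\E[\zeta|b-x_n(k)|^2]\le2\E[\zeta|b-x^+|^2]+2w_n(k)$. It follows that
\[
\|x_l(k)-x_n(k)\|^2\le4\big(v_l(k)-v_n(k)\big)+6\beta_l(k)+\frac8p\,w_n(k).
\]
Sum this inequality along a closed directed walk that visits every agent. The differences $v_l(k)-v_n(k)$ cancel. Any two agents are joined by part of the walk, so the triangle and Cauchy--Schwarz inequalities yield
\[
\delta(k)^2\le C\sum_n\big(w_n(k)+\epsilon_n(k)\big)+Ck^{-2\kappa}.
\]
Summing over $k$, and using~\eqref{eq:budget} and the first inequality, completes the proof.
\end{proof}

\subsection{Proofs of Theorem~\ref{th:eff} and Theorem~\ref{th:lag}}

\begin{proof}[Proof of Theorem~\ref{th:eff}]
Let $\alpha=1/2+\kappa$, so that $1<\alpha\le3/2$ and $\alpha\le2\kappa$. For large $t$ put $s=t-\lceil\sqrt t\,\rceil$ and $R=R(s,t)$. Then $R\le e(s)+Ct^{-3/2}$. By Lemma~\ref{lm:agree}, some $k\in[s,t)$ satisfies
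\[
\delta(k)^2\le CR\,t^{-1/2}+Ct^{-2\kappa}.
\]
Applying~\eqref{eq:generic2} at time $k$ gives
\[
e(k)\le CR\,t^{-1/2}+C\sqrt R\,t^{-3/4}+Ct^{-\alpha}.
\]
Since $v_n$ is nonincreasing, Lemma~\ref{lm:cent} gives $e(t)\le e(k)+v^*(k)-v^*(t)\le e(k)+Ct^{-3/2}$. Moreover, $C\sqrt R\,t^{-3/4}\le R/4+Ct^{-3/2}$. Hence, for all $t$ beyond a fixed time,
\[
e(t)\le\tfrac12e(s)+Ct^{-\alpha}\qquad\text{and}\qquad(t/s)^\alpha\le\tfrac32 .
\]
Thus $t^\alpha e(t)\le\frac34s^\alpha e(s)+C$. Since $e$ is bounded, induction on $t$ shows that $e(t)\le Ct^{-\alpha}$.

Lemma~\ref{lm:agree} now gives $\epsilon_n(t)\le CR(t,t+1)\le Ct^{-\alpha}$. By orthogonality,
\[
\E|a_n(t)-\theta|^2-v^*(t)=\|a_n(t)-x^*(t)\|^2=\epsilon_n(t)+e_n(t).
\]
This proves~\eqref{eq:main}. Because $\alpha>1$, efficiency follows from~\eqref{eq:cent2}.
\end{proof}

The loss in~\eqref{eq:generic2} comes from applying the Cauchy--Schwarz inequality at each time separately. On an undirected link the successive disagreements are uncorrelated, and we can sum them first.

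\begin{proof}[Proof of Theorem~\ref{th:lag}]
(1) All sums over $t$ below run from $T$ to $2T-1$. Theorem~\ref{th:eff} with $\kappa=1$ gives $R(T,2T)\le C/T$. By Lemma~\ref{lm:agree},
\begin{equation}
\label{eq:sumdelta}
\sum_t\delta(t)^2\le C/T .
\end{equation}
Each difference $x_l(t)-x_n(t)$ is a sum of differences along the edges of a fixed path. In view of~\eqref{eq:generic} and~\eqref{eq:sumdelta}, it suffices to prove that, for every edge $\{i,j\}$ and every agent $l$,
\begin{equation}
\label{eq:goal}
\Big|\sum_t\E\big[(x_i(t)-x_j(t))^\top g_l^t(\theta)\big]\Big|\le C/T .
\end{equation}

Write $\zeta(t)=\zeta_{ij}(t)=\zeta_{ji}(t)$ and $p=p_{ij}$. Define
\[
d(t)=\zeta(t)\big(x_i(t)-x_j(t)\big),\qquad\mathcal G(t)=\sigma\big(\zeta(s),\ \zeta(s)x_i(s),\ \zeta(s)x_j(s):s<t\big).
\]
Both agents know the history of their common link, so $\mathcal G(t)\subseteq\F_i(t)\cap\F_j(t)$. Hence $x_i(t)$ and $x_j(t)$ have the same conditional mean given $\mathcal G(t)$, namely $\E[\theta\,|\,\mathcal G(t)]$. Since $\zeta(t)$ is independent of $\mathcal G(t)$, $x_i(t)$ and $x_j(t)$ jointly, we have $\E[d(t)\,|\,\mathcal G(t)]=0$. Also, $d(t)$ is $\mathcal G(t+1)$-measurable. So the $d(t)$ are orthogonal, and~\eqref{eq:sumdelta} gives
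\[
\Big\|\sum_t\frac{d(t)}t\Big\|^2\le\frac1{T^2}\sum_t\delta(t)^2\le\frac C{T^3}.
\]

The cumulative score $S(t)=t\,g_l^t(\theta)$ is a martingale for the filtration $\sigma(\theta)\vee\F^*(t)$. It satisfies $\|S(2T)\|\le C\sqrt T$, and $d(t)$ is $\F^*(t)$-measurable. Using the independence of $\zeta(t)$ again,
\[
p\sum_t\E\big[(x_i(t)-x_j(t))^\top g_l^t(\theta)\big]=\sum_t\frac1t\,\E\big[d(t)^\top S(t)\big]=\E\Big[\Big(\sum_t\frac{d(t)}t\Big)^{\!\top}S(2T)\Big].
\]
The right side is at most $CT^{-3/2}\cdot T^{1/2}$ in absolute value. This proves~\eqref{eq:goal}, and hence $\sum_te_n(t)\le C/T$.

(2) Let $U=\nabla\ell_l(y_l(t),\theta)$. Given $\theta$, the signal $y_l(t)$ is independent of $\F_n(t)$. Hence $\E[(x_n(t)-\theta)^\top U]=0$. The estimate $x^*(t)$ is symmetric in $y_l(1),\ldots,y_l(t)$. Together with~\eqref{eq:cent2}, this gives
\[
\E\big[(x^*(t)-x_n(t))^\top U\big]=\E\big[(x^*(t)-\theta)^\top g_l^t(\theta)\big]=\frac1t\,\E\tr\big(I(\theta)^{-1}I_l(\theta)\big)+O(t^{-3/2}).
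\]
The left side is at most $(e_n(t)\,\E\tr I_l(\theta))^{1/2}$. Therefore
\[
\liminf_{t\to\infty}t^2e_n(t)\ge\frac{\big(\E\tr(I(\theta)^{-1}I_l(\theta))\big)^2}{\E\tr I_l(\theta)}>0. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{th:finite}}
The same two forces act here, on the exponential scale. An agent's confidence under the wrong state can rarely coexist with a doubting neighbor, or with contrary signals of its own. Since these errors must be compared along paths, we use tolerances on separated scales.

\begin{proof}
Write $P=\Pb_\vt$, $Q=\Pb_{\vt'}$, $D_l=D_l(\vt,\vt')$ and $D=\sum_lD_l$. Let $\lambda_n(t)$ be the logarithm of $dP/dQ$ on $\F_n(t)$. Let $\Lambda_n(t)$ be the log-likelihood ratio of agent $n$'s own first $t$ signals. By Bayes' rule, $\lambda_n(t)$ differs from the posterior log-odds by a constant. So the report $\widetilde\lambda_n(t)$ satisfies $|\widetilde\lambda_n(t)-\lambda_n(t)|\le h_t+C$.

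We have $\E_P\exp(\lambda_n(t)-\sum_l\Lambda_l(t))=\E_Qe^{\lambda_n(t)}=1$. Markov's inequality, the Borel--Cantelli lemma and the strong law of large numbers give $\limsup_t\lambda_n(t)/t\le D$, $P$-a.s.

Call a number $r$ \emph{attained} if $P(\lambda_n(t)\le(r-s)t)$ decays exponentially in $t$ for all $n$ and all $s>0$. Zero is attained, because $\E_Pe^{-\lambda_n(t)}=1$. The attained numbers form a closed set, and every number below an attained one is attained. Let $r$ be the largest attained number in $[0,D]$. By the Borel--Cantelli lemma, it suffices to show that $r=D$.

Suppose that $r<D$, and put $\eta=(D-r)/(2N)$. For every $s>0$ there is $c(s)>0$, and there is also $c_0>0$, such that for all $l$ and all $0\le k<N$,
\begin{equation}
\label{eq:tails}
P\big(\widetilde\lambda_l(t-k)\le(r-s)t\big)=O(e^{-c(s)t}),\qquad P\big(\Lambda_l(t-k)\le(D_l-\eta)t\big)=O(e^{-c_0t}).
\end{equation}
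The first bound holds because $r$ is attained and $h_t=o(t)$. The second is Chernoff's bound, which applies because $\E_Pe^{-\Lambda_l(1)}=1$. Define the tolerances backwards by
\[
s_{N-1}=\tfrac12c_0,\qquad s_k=\tfrac12\min\{c_0,c(s_{k+1})\},\quad k=N-2,\ldots,0 .
\]

Fix $n$ and a spanning tree rooted at $n$ in which every parent observes its children. Let $k(l)$ be the depth of agent $l$, and define
\[
A_l=\big\{\widetilde\lambda_l(t-k(l))>(r-s_{k(l)})t\big\},\qquad B_l=\big\{\Lambda_l(t-k(l))>(D_l-\eta)t\big\}.
\]
For every event $F\in\F_l(t-k(l))$, a change of measure gives
\begin{equation}
\label{eq:change}
Q(A_l\cap F)\le e^{-(r-s_{k(l)})t+o(t)}P(F).
\end{equation}
On $A_n$, at least one of three things happens.
\begin{itemize}
\item[(a)] For some parent $l$ and child $j$, the event $A_l\cap A_j^c$ occurs. Agent $l$ has seen $j$'s report, so $A_j\in\F_l(t-k(l))$. By~\eqref{eq:tails} and~\eqref{eq:change}, the $Q$-probability is at most $\exp(-(r-s_k+c(s_{k+1}))t+o(t))$, where $k=k(l)$.
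\item[(b)] For some $l$, the event $A_l\cap B_l^c$ occurs. By the same two bounds, the $Q$-probability is at most $\exp(-(r-s_{k(l)}+c_0)t+o(t))$.
\item[(c)] All the events $B_l$ occur. They are independent under $Q$, and $Q(B_l)\le e^{-(D_l-\eta)t}$ by Markov's inequality. So the $Q$-probability is at most $e^{-(D-N\eta)t}$.
\end{itemize}
In each case the exponent exceeds $r$. Hence $Q(A_n)=O(e^{-(r+2\xi)t})$ for some $\xi>0$, which can be chosen to work for every root $n$. A final change of measure gives
\[
P\big(\lambda_n(t)\le(r+\xi)t\big)\le P(A_n^c)+e^{(r+\xi)t}Q(A_n).
\]
Both terms decay exponentially. So $r+\xi$ is attained, which contradicts the choice of $r$.
\end{proof}

\section{Comparisons, Assumptions and Limitations}
\label{sec:disc}

For identically informed agents, $\gamma$ is $1/N$ times the constant of an isolated agent. The precision in Theorem~\ref{th:eff} and the rate in Theorem~\ref{th:finite} therefore grow linearly with $N$ on every strongly connected network. The bounded speed found in~\cite{HMST,HST} for finite action sets has no counterpart in these two measures. Nor does efficiency rely on decoding signals from the fine digits of an estimate. In Theorem~\ref{th:eff}, rounding to $O(\log t)$ bits per report is enough.

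Ordinary global observability cannot replace Assumption~\ref{ass:obs}. Identify $\R^2$ with the complex plane, let $\X$ be the disc of radius $2$, and take
\[
\pi(\vt)\propto(|\vt|-1)^4(2-|\vt|)^4\qquad\text{on }\Theta=\{1\le|\vt|\le2\}.
\]
Two myopic agents observe each other exactly. Their signals are $\theta^2$ and $\theta^3$, respectively, in standard planar Gaussian noise. Assumption~\ref{ass:reg} holds, and the two signal laws together identify $\theta$. As long as all past actions are zero, the first agent's posterior is invariant under rotation by a half turn, and the second agent's under rotation by a third of a turn. Both posterior means are then zero. By induction the agents play zero forever and never learn $\theta$.

The results have the following limits. They are asymptotic in $t$ for a fixed network, and we have not tracked how the constants depend on $N$. Efficiency in Definition~\ref{def:eff} is averaged over the prior, as is natural for Bayesian agents. Theorem~\ref{th:eff} applies to every equilibrium, but we do not prove that an equilibrium exists when agents are forward-looking. Theorem~\ref{th:finite} gives the almost sure rate of beliefs, as in~\cite{RJ,LJS}. It does not give the exponent of the mistake probability, which is the measure used in~\cite{HMST,HST}.

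\section{Conclusions}
\label{sec:concl}
Long-lived rational agents who see each other's estimates learn as fast as a fusion center, on every strongly connected network and in every equilibrium. The separation of time scales that Kar and Moura obtain by a choice of gains arises here from the agents' own incentives. Two questions remain. The first is whether the lag stays bounded on directed networks or with forward-looking agents, where Theorem~\ref{th:eff} gives only $O(\sqrt t)$. The second is whether agents who report beliefs about finitely many states also attain the centralized Chernoff exponent.

\appendices
\section{Proof of Lemma~\ref{lm:cent}}
\label{app:cent}

We first bound the fourth moment of $x^*-\theta$. Let $\theta'$ be a conditionally independent copy of $\theta$ given $\F^*(t)$. Then $\theta'$ has the same joint law with the signals as $\theta$ does. By Lemma~\ref{lm:aux},
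\[
\Pb(|\theta-\theta'|>r_0)\le2\,\Pb(|\theta-x^*|>r_0/2)\le Ct^{-2}.
\]
On $\mathcal E_t\cap\{|\theta-\theta'|\le r_0\}$, inequality~\eqref{eq:mono} gives $\frac\mu2|\theta-\theta'|\le|g^t(\theta)|+|g^t(\theta')|$. Proposition~\ref{prop:prel}(1) and the boundedness of $\Theta$ therefore yield $\E|\theta-\theta'|^4\le Ct^{-2}$. Since $x^*=\E[\theta'\,|\,\sigma(\theta)\vee\F^*(t)]$, Jensen's inequality and Proposition~\ref{prop:prel}(2) give
\begin{equation}
\label{eq:fourth}
\E|x^*-\theta|^4\le Ct^{-2},\qquad\big\|\bm_t|x^*-\theta|^2\big\|\le C/t .
\end{equation}

Taylor's formula at $x^*$ gives
\[
\big|g_l^t(\theta)-g_l^t(x^*)-\nabla g_l^t(x^*)(\theta-x^*)\big|\le\bm_t|\theta-x^*|^2 .
\]
The linear term has conditional mean zero given $\F^*(t)$. With~\eqref{eq:fourth}, this proves the first bound in~\eqref{eq:cent1}.

The posterior density is proportional to $\pi(x)\exp(\sum_n\sum_{s\le t}\ell_n(y_n(s),x))$. This function is continuously differentiable and compactly supported, so its gradient integrates to zero. As $\nabla\pi$ vanishes wherever $\pi$ does, we obtain
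\[
\E[g^t(\theta)\,|\,\F^*(t)]=-\frac1t\,\E[\nabla\log\pi(\theta)\,|\,\F^*(t)].
\]
The right side has norm at most $C/t$. Summing the first bound in~\eqref{eq:cent1} over $l$ now gives the second.

Finally, Taylor's formula at $\theta$ gives
\[
\big|I(\theta)(x^*-\theta)-g^t(\theta)\big|\le|g^t(x^*)|+|\nabla g^t(\theta)+I(\theta)|\,|x^*-\theta|+\bm_t|x^*-\theta|^2 .
\]
Each term on the right has norm at most $C/t$, by~\eqref{eq:cent1}, \eqref{eq:fourth}, Proposition~\ref{prop:prel}(1) and the Cauchy--Schwarz inequality. Since $|I(\theta)^{-1}|\le1/\mu$, this proves~\eqref{eq:cent2}. The expansion of $v^*(t)$ follows because $\|I(\theta)^{-1}g^t(\theta)\|^2=\gamma/t$. \hfill$\square$

\end{document}
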